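\documentclass{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\OO}{\mathscr{O}}
\renewcommand{\L}{\mathscr{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
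\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{Rational points of bounded height on nonabelian GIT quotient stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cX$ be a proper Deligne-Mumford stack over a number field, presented as a GIT quotient of a positively graded representation $V$ of a split special reductive group, with no unstable divisor. We prove the lower bound that Darda and Yasuda predict for the number of rational points of bounded raised anticanonical height on $\cX$. When $V$ is generically spanned by its covariants, we prove their asymptotic formula, and we obtain the predicted order of growth for every big raised height.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
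Let $\cX$ be a smooth proper Deligne-Mumford stack over a number field $F$. A \textit{raised height} on $\cX(F)$ is the height attached to a line bundle, multiplied by a factor that records the twisted sectors to which a point reduces. Darda and Yasuda \cite{DY} conjecture an asymptotic formula for the number of points of bounded raised height. Like the earlier conjecture of Ellenberg, Satriano and Zureick-Brown \cite{ESZB}, it is designed to contain the Batyrev-Manin conjecture for varieties and Malle's conjecture for number fields. Apart from varieties and classifying stacks, formulas of this kind have been proved for weighted projective stacks \cite{darda}, for split toric stacks \cite{DYtoric,bongiorno}, and for stacky modular curves \cite{DH}. All stabilizers in these examples are abelian.

The purpose of this paper is to treat quotients of a vector space $V$ by a nonabelian group $G$. A rational point of such a stack is a short vector in a lattice in $V$, and the lattice has a parahoric level at each prime of twisted reduction. The twisted sectors affect the order of growth only through levels as large as a power of the height, so every estimate has to be uniform in the level. We get this uniformity from two sources. Nondivergence of unipotent flows shows that most lattices of any given level are close to round (Lemma \ref{lem:round}), and covariants turn one short vector into a spanning set of short vectors (Lemma \ref{lem:uniform}).

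We average lattice counts over a fundamental domain, as Bhargava does in \cite{bhargava}. Unipotent flows were used earlier to count rational points on homogeneous varieties \cite{GO}. For toric varieties and Grassmannians our theorems are contained in \cite{BT,FMT}.

\subsection{Setup and main theorems}\label{sec:setup}
Let $G$ be a split connected reductive group over $F$ whose derived group $G^{\der}$ is a product of groups $SL_n$ and $Sp_{2n}$. Such a group is \textit{special}: its torsors over fields are trivial. Let $\chi(G)$ be its character group, let $\rho$ be the rank of $\chi(G)$, and let $V=V_1\oplus\dots\oplus V_r$ be a representation with each $V_i$ irreducible. A character $\theta$ defines loci $V^s\subset V^{ss}$ as in \cite{king}, where we require stable points to have finite stabilizers. We assume throughout:
\begin{enumerate}
\item $V^s=V^{ss}\neq\emptyset$, and some central cocharacter of $G$ acts on $V$ with positive weights.
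\item The complement of $V^{ss}$ has codimension at least $2$.
\end{enumerate}
By (1), the stack $\cX=[V^{ss}/G]$ is smooth, proper and Deligne-Mumford. By (2), the map $\chi\mapsto\L_\chi$ identifies $\chi(G)$ with $\Pic(\cX)$. The anticanonical bundle is $\L_{\det V}$. We write $\cX(F)=V^{ss}(F)/G(F)$ for the set of isomorphism classes of $F$-points. We call a subset of $\cX(F)$ \textit{thin} if its preimage in $V(F)$ is thin in the sense of Serre. Since $G$ is connected, this includes the thin sets of \cite{DY}.

A \textit{sector} is a connected component of the stack of representable maps $B\mu_l\to\cX$, for $l\geq1$. Let $\Xi$ be the set of sectors, let $0\in\Xi$ be the untwisted sector, and put $\Xi^*=\Xi\setminus\{0\}$. Each sector has an age (Section \ref{sec:sectors}). A \textit{raising function} is a map $c:\Xi\to\RR_{\geq0}$ with $c(0)=0$. At almost every place $v$, each $x\in\cX(F_v)$ reduces to a sector $\res_v(x)$. The raised height is
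\[
H_{\chi,c}(x)=H_{\L_\chi}(x)\prod_v q_v^{c(\res_v(x))},
\]
where $H_{\L_\chi}$ is the usual height pulled back from the coarse space. At finitely many places the local factors may be chosen freely (Section \ref{sec:heights}).

\subsubsection{Anticanonical heights}
The function $c$ is \textit{adequate} if $\age(\xi)+c(\xi)\geq1$ for all $\xi\in\Xi^*$. The sectors where equality holds are \textit{junior}, and $j_c$ is their number. For a Fano stack and an adequate $c$, the conjecture in \cite[Sec~5]{DY} says that outside some thin set there are asymptotically $CB(\log B)^{\rho+j_c-1}$ points with $H_{\det V,c}\leq B$.

\begin{theorem}\label{thm:lower}
If $c$ is adequate, then for every thin set $\mathcal Z\subset\cX(F)$ we have
\[
\#\{x\in\cX(F)\setminus\mathcal Z\mid H_{\det V,c}(x)\leq B\}\gg B(\log B)^{\rho+j_c-1}.
\]
\end{theorem}

A \textit{covariant} is a $G$-equivariant polynomial map $V\to V$. Our upper bounds use one more assumption:
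\begin{enumerate}
\setcounter{enumi}{2}
\item At some point of $V$, the values of the covariants span $V$.
\end{enumerate}
This holds if each $V_i$ occurs in $V$ at least $\dim V_i$ times, so it is automatic for a torus. When it holds, let $U\subset V^{ss}$ be the open set where the covariants span, and put
\[
N_{\chi,c}(B)=\#\{x\in U(F)/G(F)\mid H_{\chi,c}(x)\leq B\}.
\]

\begin{theorem}\label{thm:main}
If (3) holds and $c$ is adequate, then there is a constant $C>0$ such that
\[
N_{\det V,c}(B)\sim CB(\log B)^{\rho+j_c-1}.
\]
\end{theorem}

Thus the conjecture holds for the Fano stacks satisfying (1)--(3), with a closed exceptional set. Neither theorem needs $\L_{\det V}$ to be ample.

\subsubsection{Big heights}
We recall the invariants of \cite[Secs~8--9]{DY}. The orbifold N\'eron-Severi space is $N^1_{\orb}=\chi(G)_\RR\oplus\RR^{\Xi^*}$. It contains the classes
\[
[\chi,c]=\chi+\sum_{\xi\in\Xi^*}c(\xi)[\xi],\qquad K_{\orb}=-\det V+\sum_{\xi\in\Xi^*}(\age(\xi)-1)[\xi].
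\]
A \textit{stacky curve} on $\cX$ is a representable map from a smooth proper orbifold curve over $\overline F$. It pairs with $\chi$ to give the degree of $\L_\chi$, and with $[\xi]$ to give the number of its orbifold points that lie in the sector $\xi$. The \textit{orbifold pseudoeffective cone} consists of the classes that are nonnegative on every covering family of stacky curves.

Suppose $[\chi,c]$ is \textit{big}, meaning that it lies in the interior of this cone. Let $a$ be the least real number for which $a[\chi,c]+K_{\orb}$ is in the cone, and let $b$ be the codimension of the smallest face containing that class. The general conjecture predicts an asymptotic $CB^a(\log B)^{b-1}$ outside a thin set.

\begin{theorem}\label{thm:big}
Suppose (3) holds. The orbifold pseudoeffective cone is generated by the classes $[\xi]$, for $\xi\in\Xi^*$, together with the classes
\begin{equation}\label{eq:ell}
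\ell_i=\det V_i-\sum_{\xi\in\Xi^*}\age_{V_i}(\xi)[\xi],\qquad i=1,\dots,r.
\end{equation}
For every big class $[\chi,c]$ we have $N_{\chi,c}(B)\asymp B^a(\log B)^{b-1}$.
\end{theorem}

See \eqref{eq:age} for the definition of $\age_{V_i}$.

\begin{remark}
We do not prove the conjecture for all linear GIT quotients. Without (3) we have no upper bound, and Theorem \ref{thm:big} gives the order of growth but not the existence of a leading constant.
\end{remark}

\begin{example}[Weighted Grassmannians \cite{CR}]
Let $G=GL_m$, $\theta=\det$, and $V=\bigoplus_{i=1}^nF^m\otimes\det^{a_i}$, with $n>m$ and $a_i\geq0$. A tuple $(y_1,\dots,y_n)$ is semistable when it has rank $m$, and (1) and (2) hold. If $a_1=\dots=a_m=0$, the maps $\det(y_1,\dots,y_m)^{a_i}y_j$ with $j\leq m$ show that (3) holds.

Take $m=2$ and $(a_i)=(0,\dots,0,l-1)$ with $l\geq 2$. The twisted sectors have ages $(n-2)j/l$ for $0<j<l$. With $c=0$ we are counting points on the coarse space, and we find
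\[
N_{\det,0}(B)\asymp\begin{cases}B^{n+2l-2}&l<n-2,\\ B^{3l}\log B&l=n-2,\\ B^{3l}&l>n-2.\end{cases}
\]
In the first two cases Theorem \ref{thm:main} gives an asymptotic formula.
\end{example}

\begin{example}[Binary forms]
Let $G=GL_2$, $\theta=\det$, and $V=(\Sym^nF^2\otimes\det^{(1-n)/2})^{\oplus m}$, with $n\geq3$ odd and $(m,n)\neq(1,3)$. Then (1) and (2) hold, and $\cX$ has points with dihedral stabilizer of order $2n$. For $m=1$, Theorem \ref{thm:lower} applies to the moduli stack of stable binary forms. For $m\geq n+1$ all three theorems apply, and $\cX$ compactifies the space of rational normal curves of degree $n$ in $\PP^{m-1}$.
\end{example}

\subsection{Conventions and notation}
We fix a split maximal torus $T\subset G$ with cocharacter lattice $X_*$, and write $\fg$ for the Lie algebra of $G$. The adele ring of $F$ is $\AA$. At a finite place $v$ we write $\OO_v$ for the integers, $\pi$ for a uniformizer, $\kappa$ for the residue field, and $q=q_v$ for its size. Absolute values are normalized so that the product formula holds. Implied constants may depend on $F$, $G$, $V$, $\theta$, the height, the thin set, and the choices of $S$ and $\varphi$ made below. They never depend on the variables $g$, $d$, $P$, $R$ or on a place outside $S$.

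\section{Sectors and stacky curves}
We describe the sectors in terms of $T$ and then compute the pseudoeffective cone.

\subsection{Sectors and rational cocharacters}\label{sec:sectors}
Let $\xi\in X_*\otimes\QQ$ have order $l$ modulo $X_*$, and put $\lambda=l\xi$. We attach to $\xi$ the embedding $\lambda^{-1}:\mu_l\to T$. Its fixed space $V^\xi$ is the sum of the weight spaces $V_w$ with $w(\xi)\in\ZZ$. Its centralizer $G^\xi$ is connected because $G^{\der}$ is simply connected \cite{steinberg}. The roots of $G^\xi$ are the roots $\alpha$ of $G$ with $\alpha(\xi)\in\ZZ$.

Geometric conjugacy classes of embeddings $\mu_l\to G$ correspond to Weyl orbits of embeddings into $T$. The sectors are therefore the stacks
\[
[(V^\xi\cap V^{ss})/G^\xi],
\]
where $\xi$ runs over the finitely many Weyl orbits in $X_*\otimes\QQ/\ZZ$ for which $V^\xi$ meets $V^{ss}$ (see \cite[Sec~2]{webb} for this decomposition over $\mathbb C$). Each is defined over $F$ and geometrically irreducible. From now on we identify $\Xi$ with a set of representatives in $X_*\otimes\QQ$ containing $0$.

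If $\mu_l$ acts on a representation $W$ with characters $\zeta\mapsto\zeta^{e}$, where $0\leq e<l$, then its age on $W$ is the sum of the numbers $e/l$. Summing over the $T$-weights of $W$ with multiplicity, we get
\begin{equation}\label{eq:age}
\age_W(\xi)=\sum_w\big(\lceil w(\xi)\rceil-w(\xi)\big),\qquad \age(\xi)=\age_V(\xi)-\age_{\fg}(\xi).
\end{equation}
Note that $\age_\fg(\xi)$ is the number of positive roots $\alpha$ with $\alpha(\xi)\notin\ZZ$.

\subsection{The cone of covering curves}
Put $\fa=\Hom(\chi(G),\RR)$. We regard elements of $N^1_{\orb}$ as linear functions of $z=(\beta,t)\in\fa\times\RR^{\Xi^*}$, and we abbreviate
\[
h=[\chi,c],\qquad k=-K_{\orb}.
\]
Define
\[
\cC=\{z\mid \ell_i(z)\geq0\text{ for all }i,\ \ t_\xi\geq0\text{ for all }\xi\in\Xi^*\}.
\]
The central cocharacter in (1) gives a point with $t=0$ at which every $\ell_i$ is positive, so $\cC$ has nonempty interior. The center of $G$ acts on $V$ with finite kernel, so the characters $\det V_i$ span $\chi(G)_\RR$ and $\cC$ contains no line.

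\begin{proposition}\label{prop:cone}
If (3) holds, then $\cC$ is the closed cone generated by the classes of covering families of stacky curves.
\end{proposition}
\begin{proof}
A stacky curve consists of an orbifold curve with coarse moduli map $p$, a $G$-bundle $E$ on it, and a nowhere unstable section of the associated bundle $E_V$. If its class is $z$, then $\deg p_*E_{V_i}=\ell_i(z)$. A general member of a covering family meets $[U/G]$, so the covariants give sections of $p_*E_{V_i}$ that generate it generically. Hence $z\in\cC$.

Conversely, let $z=(\beta,t)$ be a rational interior point of $\cC$. After scaling, we may assume that $t$ is integral, that $\beta+\sum t_\xi\xi$ is the image in $\fa$ of an element of $X_*$, and that $\ell_i(z)\geq(\dim V_i)^2$ for all $i$. Give $\PP^1$ an orbifold structure with $t_\xi$ points of the order of $\xi$, for each $\xi$. This curve carries a $T$-bundle with these local types and with degree $\beta$. So the smooth stack of $G$-bundles with the same invariants is nonempty.

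Let $E$ be a general point of a component of that stack. The splitting type of $p_*E_{V_i}$ is constant near $E$, so the Kodaira-Spencer map
\begin{equation}\label{eq:ks}
H^1(\PP^1,p_*E_\fg)\to H^1(\PP^1,\End(p_*E_{V_i}))
\end{equation}
vanishes. We now use the usual argument for rigid bundles on $\PP^1$ (compare \cite{ramanathan}). Suppose $p_*E_{V_i}=A\oplus A'$, with both terms nonzero and with every degree in $A$ exceeding every degree in $A'$ by at least $2$. Then $\Hom(A',A)\otimes\omega_{\PP^1}$ is globally generated. By Serre duality and the vanishing of \eqref{eq:ks}, the sheaf map $p_*E_\fg\to\Hom(A,A')$ is zero. The generic fiber of $A$ is then $\fg$-stable, which contradicts the irreducibility of $V_i$.

Consecutive degrees in the splitting type therefore differ by at most $1$. By our scaling they are all nonnegative. So sections of $E_V$ evaluate onto $V$ at ordinary points and onto $V^\xi$ at points of type $\xi$. By (2), a general section is nowhere unstable. These sections form a covering family of class $z$.
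\end{proof}

Dualizing gives the first assertion of Theorem \ref{thm:big}. It also shows that $h$ is big exactly when it is positive on $\cC\setminus\{0\}$, and that in this case
\begin{equation}\label{eq:ab}
a=\max_{z\in\cC\setminus\{0\}}\frac{k(z)}{h(z)}>0,\qquad b=\dim\{z\in\cC\mid k(z)=ah(z)\}.
\end{equation}

\section{The counting function}
We rewrite the number of rational points as an average of lattice sums.

\subsection{Preliminaries}
Choose a finite set $S$ of places containing the archimedean ones. We take it large enough that $\cX$ extends to a smooth proper tame Deligne-Mumford stack over $\OO_S$, with the same sectors in every fiber. We will enlarge $S$ finitely many times in order to spread out data defined over $F$.

Let $v\notin S$. Normalize Haar measures so that $G(\OO_v)$ and the $V_i(\OO_v)$ have volume $1$. For any $\xi=\lambda/l\in X_*\otimes\QQ$, put $\OO'=\OO_v[s]/(s^l-\pi)$ and $\pi^\xi=\lambda(s)$. Define
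\[
\Lambda_\xi=V(F_v)\cap\pi^\xi V(\OO')=\bigoplus_w\pi^{\lceil w(\xi)\rceil}V_w(\OO_v),\qquad
K_\xi=G(F_v)\cap\pi^\xi G(\OO')\pi^{-\xi}.
\]
We call the lattices $g\Lambda_\xi$, with $g\in G(F_v)$ and $\xi\in X_*\otimes\QQ$, \textit{admissible}. An admissible lattice is the direct sum of its intersections with the $V_i(F_v)$. It is preserved by any covariant with coefficients in $\OO_v$, since a covariant commutes with $g\pi^\xi$.

Reducing $\pi^{-\xi}y$ modulo $s$ gives a surjection $\Lambda_\xi\to V^\xi(\kappa)$. For $\xi\in\Xi$, let $\Omega_\xi\subset\Lambda_\xi$ be the preimage of the semistable locus. We enlarge $S$ so that it is never empty. The next two lemmas are an explicit form of the orbifold formula for $p$-adic volumes (compare \cite{GWZ}).

\begin{lemma}\label{lem:local}
Every $y\in V^{ss}(F_v)$ lies in $g\Omega_\xi$ for a unique $\xi\in\Xi$ and a unique coset $gK_\xi\subset G(F_v)$. Moreover $\xi=\res_v(y)$.
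\end{lemma}
\begin{proof}
By the valuative criterion of \cite{BV}, there is a unique $l$ for which $y$ extends to a representable map $[\Spec\OO'/\mu_l]\to\cX$, and the extension is unique up to unique isomorphism. By definition, $\res_v(y)$ is the sector of its closed fiber.

The extension is a $\mu_l$-equivariant $G$-torsor over $\OO'$ with an equivariant map to $V^{ss}$. By Lang's theorem for the connected groups $G$ and $G^\xi$, the closed fiber of this torsor is trivial, with $\mu_l$ acting through $\lambda^{-1}$ for $\xi=\lambda/l=\res_v(y)$. This equivariant trivialization lifts to $\OO'$, because $G$ is smooth and $l$ is invertible. We obtain $y_1\in V^{ss}(\OO')$ with $y_1(\zeta s)=\lambda(\zeta)^{-1}y_1(s)$. The vector $\pi^\xi y_1$ is $\mu_l$-invariant, so it lies in $\Omega_\xi$, and it is $G(F_v)$-conjugate to $y$.

Conversely, any relation $y\in g'\Omega_{\xi'}$ defines a representable extension in this way. Uniqueness of the extension gives $\xi'=\xi$ and $\pi^{-\xi}g^{-1}g'\pi^\xi\in G(\OO')$.
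\end{proof}

For a smooth variety $Y$ over $\kappa$, write $[Y]=q^{-\dim Y}\#Y(\kappa)$.

\begin{lemma}\label{lem:volumes}
For $\xi\in\Xi$ we have
\[
\vol(\Lambda_\xi\cap V_i(F_v))=q^{-(\det V_i)(\xi)-\age_{V_i}(\xi)},\qquad \vol K_\xi=q^{-\age_\fg(\xi)}[G^\xi]/[G].
\]
\end{lemma}
\begin{proof}
The first formula is immediate from \eqref{eq:age}. For the second, reduce $\pi^{-\xi}g\pi^\xi$ modulo $s$. This gives a map $K_\xi\to G^\xi(\kappa)$. It is onto, because its image contains $T(\kappa)$ and the root groups of $G^\xi$. Its kernel lies in the big cell, and there it is the product of $\ker(T(\OO_v)\to T(\kappa))$ and the root subgroups of levels $\lfloor\alpha(\xi)\rfloor+1$. With respect to an invariant integral volume form, the kernel has volume $q^{-\dim G^\xi-\age_\fg(\xi)}$ and $G(\OO_v)$ has volume $[G]$.
\end{proof}

Put $\delta(0)=2$, and $\delta(\xi)=1$ for $\xi\in\Xi^*$. The unstable locus in $V^\xi$ has codimension at least $\delta(\xi)$.

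\begin{lemma}\label{lem:cover}
For $\xi\in\Xi$, the set $\Lambda_\xi\setminus\Omega_\xi$ is covered by admissible lattices whose volumes have sum $O(q^{-\delta(\xi)}\vol\Lambda_\xi)$.
\end{lemma}
\begin{proof}
The stabilizer of an unstable point lies in its Kempf parabolic, and every maximal torus of that parabolic contains a destabilizing cocharacter \cite{kempf}. So a point of $V^\xi$ is unstable for $G$ if and only if it is unstable for $G^\xi$.

By \cite{kempf,hoskins}, the unstable locus of $V^\xi$ is a finite disjoint union of strata $G^\xi\times^{P_\nu}Y_\nu$. Here $\nu\in X_*$, the group $P_\nu\subset G^\xi$ is the parabolic defined by $\nu$, and $Y_\nu$ is a nonempty open subset of the sum $V^\xi_{\nu\geq0}$ of the nonnegative $\nu$-weight spaces. We spread these strata out over $\OO_S$. The unstable points of $V^\xi(\kappa)$ are then covered by the $G^\xi(\kappa)$-translates of the subspaces $V^\xi_{\nu\geq0}(\kappa)$. For each $\nu$ there are $O(q^{\dim G^\xi/P_\nu})$ translates, and
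\[
\dim G^\xi/P_\nu+\dim V^\xi_{\nu\geq0}\leq\dim V^\xi-\delta(\xi).
\]
The preimage of $V^\xi_{\nu\geq0}(\kappa)$ in $\Lambda_\xi$ is $\Lambda_{\xi-\epsilon\nu}$, for small rational $\epsilon>0$. Since $K_\xi$ surjects onto $G^\xi(\kappa)$, the preimages of the translates are admissible too.
\end{proof}

\subsection{Heights}\label{sec:heights}
Lifted to $V^{ss}(F)$, a raised height takes the form $H_{\chi,c}(y)=\prod_vH_v(y)$. Each $H_v:V^{ss}(F_v)\to\RR_{>0}$ is continuous, and
\begin{equation}\label{eq:height}
H_v(gy)=|\chi(g)|_vH_v(y)\quad\text{for all }v,\qquad H_v|_{\Omega_\xi}=q^{c(\xi)-\chi(\xi)}\quad\text{for }v\notin S.
\end{equation}
Indeed, once $S$ is large, the unraised local height at $v\notin S$ is $1$ on $V^{ss}(\OO')$, so it is $|\chi(\pi^\xi)|_v$ on $\Omega_\xi$. Our theorems hold for any system of continuous functions satisfying \eqref{eq:height}. Write $F_S=\prod_{v\in S}F_v$ and $H_S=\prod_{v\in S}H_v$.

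\begin{lemma}\label{lem:phi}
Let $\chi\neq0$ and $\eta>0$. There is a continuous function $\varphi\geq0$ with compact support in $V^{ss}(F_S)$ such that $|\log H_S|\leq\eta$ on $\supp\varphi$ and
\[
\int_{G(F_S)}\varphi(g^{-1}y)\,dg=1\qquad\text{for all }y\in V^{ss}(F_S).
\]
\end{lemma}
\begin{proof}
We first find a compact subset of $V^{ss}(F_v)$ meeting every orbit. Choose semi-invariants $f_j$ of one weight $n\theta$ that cut out the unstable locus, and put $f=\max|f_j|_v$. By (1), every orbit meets the closed unit ball. In each semistable orbit choose a point of the ball where $f$ is at least half its supremum on the intersection of the orbit with the ball.

Suppose the chosen points accumulate at an unstable point $y$. By \cite{kempf} there is an $F_v$-rational cocharacter $\nu$ with $\theta(\nu)<0$ for which $\lim_{\tau\to0}\nu(\tau)y$ exists. Multiply $\nu(\tau)$ by a fixed contracting central element and take $\tau$ small. This gives $g$ with $\|gy\|<1$ and $|\theta(g)|_v^n>2$. Applying $g$ to a chosen point near $y$ contradicts the choice of that point. So the chosen points have compact closure in $V^{ss}(F_v)$.

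Take the product of these compact sets over $v\in S$, and use the center at an archimedean place to move it into $\{H_S=1\}$. Let $\psi\geq 0$ be continuous, positive on the resulting set, and supported in a small compact neighborhood of it. The action on $V^{ss}$ is proper, so the orbital integral of $\psi$ is a positive continuous function. Divide $\psi$ by this function.
\end{proof}

\subsection{Unfolding}\label{sec:unfold}
Fix any nonzero continuous $\varphi\geq0$ with compact support in $V^{ss}(F_S)$. When (3) is not assumed, we set $U=V^{ss}$.

A \textit{level} is a family $d=(\xi_v)_{v\notin S}$ of elements of $\Xi$, almost all zero. We write $v\mid d$ if $\xi_v\neq0$. For $\xi\in\Xi^*$ let $d_\xi$ be the product of the $q_v$ with $\xi_v=\xi$, and put $|d|=\prod_\xi d_\xi$. To $g\in G(\AA)$ and $d$ we attach the point $z(g,d)=(\beta,t(d))$ given by
\[
\beta(\chi')=\log|\chi'(g)|-\sum_{v\mid d}\chi'(\xi_v)\log q_v\quad(\chi'\in\chi(G)),\qquad t_\xi(d)=\log d_\xi.
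\]
For fixed $d$, the map $g\mapsto\beta$ identifies $G(F)\backslash G(\AA)$ with the product of $\fa$ and the space $G(F)\backslash G(\AA)^1$, which has finite volume.

For $1\leq P\leq\infty$ define a function on $V(\AA)$ by
\[
\Phi^P_d=\varphi\cdot\prod_{v\notin S,\ q_v\leq P}\frac{\mathbf 1_{\Omega_{\xi_v}}}{\vol K_{\xi_v}}\prod_{v\notin S,\ q_v>P}\frac{\mathbf 1_{\Lambda_{\xi_v}}}{\vol K_{\xi_v}}.
\]
We will compare the sum and the integral
\[
\Sigma^P(g,d)=\sum_{y\in U(F)}\Phi^P_d(g^{-1}y),\qquad I^P(g,d)=\int_{V(\AA)}\Phi^P_d(g^{-1}y)\,dy,
\]
where $dy$ gives $V(\AA)/V(F)$ volume $1$. For a measurable set $E\subset\fa\times\RR^{\Xi^*}$, put
\[
\cN(E)=\sum_d\int_{z(g,d)\in E}\Sigma^\infty(g,d)\,dg,\qquad \cM(E)=\sum_d\int_{z(g,d)\in E}I^\infty(g,d)\,dg,
\]
with $g$ running over $G(F)\backslash G(\AA)$.

If $\Phi^\infty_d(g^{-1}y)\neq0$, then \eqref{eq:height} gives
\[
\log H_{\chi,c}(y)=h(z(g,d))+\log H_S(g_S^{-1}y).
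\]
Unfold the integral defining $\cN$. By Lemma \ref{lem:local}, each $y$ contributes for exactly one level, and the integral over each $G(F_v)$ with $v\notin S$ equals $1$. Therefore
\begin{equation}\label{eq:unfold}
\cN(\{h\leq\log B\})=\sum_{y\in U(F)/G(F)}\frac1{\#G_y(F)}\int_{G(F_S)}\varphi(g^{-1}y)\,\mathbf 1\big[H_{\chi,c}(y)\leq BH_S(g^{-1}y)\big]\,dg.
\end{equation}

\subsection{The main term}
By Lemma \ref{lem:volumes}, there is a constant $C_0>0$ such that
\begin{equation}\label{eq:I}
I^P(g,d)=C_0\,e^{k(z(g,d))}\,\frac{w_P(d)}{|d|},\qquad
w_P(d)=\prod_{v\mid d}\frac{[G]}{[G^{\xi_v}]}\prod_{v\notin S,\ q_v\leq P}[V^{\xi_v}\cap V^{ss}].
\end{equation}
Define
\[
\epsilon_P(d)=\sum_{v\notin S,\ q_v>P}q_v^{-\delta(\xi_v)}.
\]
Since $[V^\xi\cap V^{ss}]=1-O(q^{-\delta(\xi)})$, we have
\begin{equation}\label{eq:Itail}
0\leq I^P-I^\infty\ll\epsilon_P(d)I^1.
\end{equation}

\begin{lemma}\label{lem:levels}
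Let $Q$ be a half-open unit cube in $\RR^{\Xi^*}$.
\begin{enumerate}
\item[(a)] Summing over the levels with $t(d)\in Q$, we have
\[
\sum w_1(d)/|d|\ll1,\qquad\sum\epsilon_P(d)w_1(d)/|d|\ll1/P.
\]
\item[(b)] There is an $A_0$ such that $\sum_{t(d)\in Q}w_\infty(d)/|d|\gg1$ whenever $Q\subset[A_0,\infty)^{\Xi^*}$.
\item[(c)] Let $c$ be adequate. As $L\to\infty$, the measures
\[
L^{-j_c}\sum_dw_\infty(d)\prod_\xi d_\xi^{-\age(\xi)-c(\xi)}\cdot(\text{unit mass at }t(d)/L)
\]
converge vaguely to a positive multiple of Lebesgue measure on the orthant spanned by the junior coordinates.
\end{enumerate}
\end{lemma}
\begin{proof}
The local factor of $w_P$ is $1+O(q^{-2})$ if $\xi_v=0$ and $1+O(q^{-1})$ otherwise. Comparing Euler products gives
\[
\sum_dw_P(d)\prod_\xi d_\xi^{-s_\xi}=D_P(s)\prod_\xi\zeta_F(s_\xi).
\]
Here $D_P$ is a Dirichlet series that converges absolutely when all $\operatorname{Re}s_\xi>1/2$, and it is positive when all $s_\xi\geq1$. The sum of $1/N\mathfrak n$ over the ideals with $\log N\mathfrak n\in[u,u+1)$ is bounded, and it tends to the residue of $\zeta_F$ as $u\to\infty$. Convolving with the coefficients of $D_P$ and using dominated convergence gives (b), (c), and the first bound in (a).

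Removing $v$ from $d$ and applying that bound to a translate of $Q$ shows that the levels with $v\mid d$ contribute $O(1/q_v)$ to the first sum in (a). The second sum is therefore $O(\sum_{q_v>P}q_v^{-2})=O(1/P)$.
\end{proof}

\section{Counting lattice points uniformly in the level}

\subsection{Preparation}
If (3) holds, fix finitely many covariants $\phi_j$ that span $V$ at every point of $U$, and assume that their coefficients lie in $\OO_S$. Choose a ball in $V(F_\infty)$ and, for each finite $v\in S$, an $\OO_v$-lattice $\Lambda_v$ that splits along the $V_i$. We take them large enough that their product contains $\supp\varphi$, and also the sets $\phi_j(\supp\varphi)$ if (3) holds.

Given $g\in G(\AA)$ and admissible lattices $\Lambda_v$ for $v\notin S$, almost all equal to $V(\OO_v)$, put
\[
M=\{y\in V(F)\mid g_v^{-1}y\in\Lambda_v\text{ for all finite }v\}.
\]
This is an $\OO_F$-module. We view it as a Euclidean lattice by embedding it in $V(F_\infty)$ through $y\mapsto g_\infty^{-1}y$. It is the direct sum of the lattices $M_i=M\cap V_i(F)$. When $\Lambda_v=\Lambda_{\xi_v}$ for a level $d$, we write $M(g,d)$ for $M$. By Lemma \ref{lem:volumes},
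\begin{equation}\label{eq:covol}
\covol M_i(g,d)\asymp e^{-\ell_i(z(g,d))},\qquad I^1(g,d)\asymp\frac1{\covol M(g,d)\prod_{v\mid d}\vol K_{\xi_v}}.
\end{equation}
Every $y$ contributing to $\Sigma^P(g,d)$ is a vector of length $O(1)$ in $M(g,d)$, and its contribution is $O(\prod_{v\mid d}\vol(K_{\xi_v})^{-1})$.

We will often use the following fact. If a lattice contains vectors of length $O(1)$ that span the ambient space, then any translate of it has $O(1/\covol)$ points in a ball of radius $O(1)$. For $R\geq1$, call $(g,d)$ \textit{$R$-fine} if $M(g,d)$ has a $\ZZ$-basis of vectors of length at most $1/R$.

\begin{lemma}\label{lem:riemann}
Fix $P<\infty$. As $R\to\infty$ we have $\Sigma^P(g,d)=(1+o(1))I^P(g,d)$, uniformly over $R$-fine pairs.
\end{lemma}
\begin{proof}
There are finitely many choices for the $\xi_v$ with $q_v\leq P$, so we may fix them. Consider the factor of $\Phi^P_d$ at these places and at $S$. Approximate it from above and below by finite sums of products of a continuous archimedean function and the indicator function of a coset of a compact open subgroup. Each term gives a Riemann sum over a translate of a lattice that is commensurable with $M(g,d)$ with bounded indices. Its mesh is $O_P(1/R)$. This proves the claim for the sum over $V(F)$.

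The complement of $U$ is $G$-stable. So for $y\notin U(F)$, the point $g_\infty^{-1}y$ lies in a fixed closed null set. The same argument shows that such $y$ contribute $o(I^P)$.
\end{proof}

The next lemma is the only step of the count, apart from the constancy of stabilizers on $U$, that uses (3).

\begin{lemma}\label{lem:uniform}
Suppose (3) holds. For all $g$, $d$ and $P$ we have
\[
\Sigma^1(g,d)\ll I^1(g,d),\qquad \Sigma^P(g,d)-\Sigma^\infty(g,d)\ll\epsilon_P(d)I^1(g,d).
\]
Moreover, there is a constant $C_1$ such that $\Sigma^1(g,d)=0$ unless $\ell_i(z(g,d))\geq-C_1$ for all $i$.
\end{lemma}
\begin{proof}
Let $M$ be defined by $g$ and arbitrary admissible lattices. Suppose there is a vector $y\in M\cap U(F)$ with $g_S^{-1}y\in\supp\varphi$. The $\phi_j$ commute with $g$ and preserve admissible lattices, so the $\phi_j(y)$ are vectors of length $O(1)$ in $M$. They span $V$ over $F$. Multiplying them by a fixed $\ZZ$-basis of $\OO_F$ gives vectors of length $O(1)$ that span $V(F_\infty)$ over $\RR$. It follows that $\covol M_i\ll1$ for each $i$, and that
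\begin{equation}\label{eq:uniform}
\#\{y\in M\cap U(F)\mid g_S^{-1}y\in\supp\varphi\}\ll1/\covol M.
\end{equation}
If no such $y$ exists, then \eqref{eq:uniform} is trivially true. Taking $M=M(g,d)$ and using \eqref{eq:covol} gives the first and last claims.

A vector that contributes to $\Sigma^P-\Sigma^\infty$ satisfies $g_v^{-1}y\in\Lambda_{\xi_v}\setminus\Omega_{\xi_v}$ for some $v$ with $q_v>P$. For each such $v$, apply \eqref{eq:uniform} with $\Lambda_{\xi_v}$ replaced in turn by the lattices of Lemma \ref{lem:cover}. The total is $O(q_v^{-\delta(\xi_v)}/\covol M(g,d))$. Now sum over $v$.
\end{proof}

Without (3) we use a version of the sieve of Ekedahl \cite{ekedahl} (see also \cite{poonen}). Working with semi-invariants makes it uniform in $g$ and $d$.

\begin{lemma}\label{lem:sieve}
If $(g,d)$ is $R$-fine and $L=1+|z(g,d)|$, then
\[
\Sigma^P(g,d)-\Sigma^\infty(g,d)\ll\big(\epsilon_P(d)+L/R\big)I^1(g,d).
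\]
\end{lemma}
\begin{proof}
Write $M=M(g,d)$ and $\mathcal V=1/\covol M$. Call $y\in M$ \textit{bad at $v$} if $g_v^{-1}y\notin\Omega_{\xi_v}$. We must count the vectors of length $O(1)$ that are bad at some $v\notin S$ with $q_v>P$. The reduction map $M\to V^{\xi_v}(\kappa)$ is surjective.

If $q_v\leq R$, its kernel contains $q_vM$, which has a basis of vectors of length at most $1$. So $O(\mathcal Vq_v^{-\delta(\xi_v)})$ of our vectors are bad at $v$. These places contribute $O(\mathcal V\epsilon_P(d))$.

From now on let $q_v>R$. Let $\mathcal T$ be the set of elements of $\OO_F$ all of whose conjugates have modulus at most $\frac12R^{1/[F:\QQ]}$. It has $\gg R$ elements, and they are distinct modulo $v$. Let $(e_j)$ be a basis of $M$ of length at most $1/R$. For any $y\in M$, the Schwartz-Zippel lemma shows that $y+\sum\tau_je_j$ is bad at $v$ for a proportion $O(1/R)$ of the choices of $\tau_j\in\mathcal T$. Averaging over $y$ in a larger ball shows that a single place $v$ contributes $O(\mathcal V/R)$. In the same way, a nonzero polynomial over $F$ of bounded degree vanishes on $O(\mathcal V/R)$ of our vectors.

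Let $f$ be a fixed semi-invariant of weight $\chi'$ on $V$ or on $V\oplus V$, with coefficients in $\OO_S$. Suppose it is nonzero on an argument $y$ made of vectors of length $O(1)$ in $M$. We claim that
\begin{equation}\label{eq:few}
\#\{v\notin S\mid v\nmid d,\ |f(g_v^{-1}y)|_v<1\}\ll L.
\end{equation}
By the product formula, $\prod_v|f(g_v^{-1}y)|_v=|\chi'(g)|^{-1}$. The factors at $S$ are $O(1)$, and the factor at $v\mid d$ is at most $q_v^{-\chi'(\xi_v)}$. The remaining factors are at most $1$ and have product $\gg e^{-\beta(\chi')}$. This proves \eqref{eq:few}.

By (2) there are coprime semi-invariants $f_1,f_2$ vanishing on the unstable locus, and we may assume that they are defined and vanish there over $\OO_S$. Their top degree homogeneous parts $f_1^+,f_2^+$ are also semi-invariants. Choose $e\in M$ of length $O(1/R)$ with $f_1^+(e)f_2^+(e)\neq0$, and put
\[
f_3(y,e)=\operatorname{Res}_\tau\big(f_1(y+\tau e),f_2(y+\tau e)\big).
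\]
This is a semi-invariant of the pair $(y,e)$. For our $e$ it is a nonzero polynomial in $y$.

Call $v$ \textit{exceptional} if $v\mid d$ or $|f_1^+(g_v^{-1}e)|_v<1$. There are $O(L)$ exceptional places, so they contribute $O(\mathcal VL/R)$. Now let $y\in M$ have length $O(1)$ and satisfy $f_3(y,e)\neq0$. If $y+\tau e$ is bad at a place $v$ that is not exceptional, then $|f_3(g_v^{-1}y,g_v^{-1}e)|_v<1$. By \eqref{eq:few} this leaves $O(L)$ places. For each of them at most $\deg f_1$ values of $\tau\in\mathcal T$ are bad. We average over $y$ once more, and recall that $f_3(y,e)=0$ for $O(\mathcal V/R)$ vectors $y$. The places that are not exceptional thus contribute $O(\mathcal VL/R)$.
\end{proof}

\subsection{Main lemma}
Tile $\fa\times\RR^{\Xi^*}$ by half-open unit cubes.

\begin{lemma}\label{lem:main}
For every $\epsilon>0$ there is an $A$ with the following properties. Let $Q$ be a cube, let $z\in Q$, and let $E\subset Q$ be measurable.
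\begin{enumerate}
\item[(a)] If $\ell_i(z)\geq A+|z|^{1/2}$ for all $i$, then $\cN(E)\geq\cM(E)-\epsilon e^{k(z)}$.
\item[(b)] If (3) holds and $\ell_i(z)\geq A$ for all $i$, then $|\cN(E)-\cM(E)|\leq\epsilon e^{k(z)}$.
\end{enumerate}
In addition, with constants independent of $\epsilon$:
\begin{enumerate}
\item[(c)] We have $\cM(Q)\ll e^{k(z)}$. If all $t_\xi\geq A_0$ on $Q$, then $\cM(Q)\gg e^{k(z)}$.
\item[(d)] If (3) holds, then $\cN(Q)\ll e^{k(z)}$, and $\cN$ is supported where all $\ell_i\geq-C_1$ and all $t_\xi\geq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (c) follows from \eqref{eq:I} and Lemma \ref{lem:levels}. Part (d) follows in the same way from Lemma \ref{lem:uniform}.

For (a) and (b), fix a small $\epsilon'>0$ and a large $P$. Let $n=\dim_\RR V(F_\infty)$. For each $d$ and $\beta$, Lemma \ref{lem:round} gives a subset of measure at most $\epsilon'$ in the fiber of $G(F)\backslash G(\AA)$ over $\beta$. By \eqref{eq:covol}, every pair with $z(g,d)\in Q$ outside this subset is $R$-fine, where
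\[
R\gg_{\epsilon'}\exp\big(\min_i\ell_i(z)/n\big).
\]
If $A$ is large in terms of $\epsilon'$ and $P$, then Lemma \ref{lem:riemann} gives $|\Sigma^P-I^P|\leq\epsilon'I^1$ for these pairs. In case (a) we can also arrange that $(1+|z|)/R\leq\epsilon'$. Apply \eqref{eq:Itail}, together with Lemma \ref{lem:sieve} in case (a) or Lemma \ref{lem:uniform} in case (b). For these pairs we get
\[
|\Sigma^\infty(g,d)-I^\infty(g,d)|\ll\big(\epsilon'+\epsilon_P(d)\big)I^1(g,d).
\]
By \eqref{eq:I} and Lemma \ref{lem:levels}(a), the total error from these pairs is $O((\epsilon'+1/P)e^{k(z)})$.

The excluded pairs contribute $O(\epsilon'e^{k(z)})$ to $\cM(E)$. Their contribution to $\cN(E)$ is nonnegative, which suffices for (a). In case (b) it is $O(\epsilon'e^{k(z)})$ by Lemma \ref{lem:uniform}. None of these implied constants depends on $\epsilon'$ or $P$, so we can choose $\epsilon'$ and $P$ in terms of $\epsilon$.
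\end{proof}

\subsection{Proofs of the main theorems}
We write $L=\log B$. When $\chi=\det V$ and $c$ is adequate, we have
\begin{equation}\label{eq:adequate}
h=\sum_i\ell_i+\sum_\xi\big(\age_V(\xi)+c(\xi)\big)t_\xi,\qquad h-k=\sum_\xi\big(\age(\xi)+c(\xi)-1\big)t_\xi.
\end{equation}
The first formula shows that $h$ is positive on $\cC\setminus\{0\}$. By the second, $h\geq k$ on $\cC$, with equality on the face where the non-junior coordinates vanish. This face has dimension $\rho+j_c$, and every $\ell_i$ is positive on its relative interior.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
After enlarging $S$, the preimage of $\mathcal Z$ is not dense in $V(F_S)$ \cite[Thm~3.5.3]{serre}. Its closure is stable under $G(F_S)$, because the split group $G$ satisfies weak approximation. Choose $\varphi\neq0$ supported outside this closure, and scale it so that its orbital integrals are at most $1$. The function $H_S$ is bounded on $\supp\varphi$. By \eqref{eq:unfold}, the number of points outside $\mathcal Z$ of height $O(B)$ is at least $\cN(\{h\leq L\})$.

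Apply Lemma \ref{lem:main}(a) with $\epsilon$ small compared with the lower bound in part (c). For a large constant $C_2$, consider the cubes on which
\[
L-C_2\leq h\leq L,\qquad \ell_i\geq A+|z|^{1/2},\qquad t_\xi\geq A_0
\]
for all $i$ and $\xi$, and on which the non-junior coordinates are at most $C_2$. By the description of the face above, there are $\gg L^{\rho+j_c-1}$ such cubes. On each of them $k=L+O(1)$, so each has $\cN(Q)\gg B$.
\end{proof}

Now assume (3), and take $\varphi$ as in Lemma \ref{lem:phi}. An element of $G$ that fixes $y\in U$ fixes the spanning vectors $\phi_j(y)$. So $G_y$ is the kernel of $G\to GL(V)$, and $n_0=\#G_y(F)$ does not depend on $y$. Then \eqref{eq:unfold} gives
\begin{equation}\label{eq:sandwich}
N_{\chi,c}(e^{-\eta}B)\leq n_0\,\cN(\{h\leq L\})\leq N_{\chi,c}(e^\eta B).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:big}]
The cone was computed in Proposition \ref{prop:cone}. Put
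\[
J(L)=\int_{\cC\cap\{h\leq L\}}e^{k(z)}dz.
\]
Subdivide $\cC$ into simplicial cones. A cone with exactly $m\geq1$ generators on the face $\{k=ah\}$ contributes $\asymp e^{aL}L^{m-1}$, and a cone with none contributes $o(e^{aL})$. So $J(L)\asymp e^{aL}L^{b-1}$ by \eqref{eq:ab}.

Take $z_0$ far inside $\cC$. Every cube meeting the support of $\cN$ lies in $\cC-z_0$, so Lemma \ref{lem:main}(d) gives $\cN(\{h\leq L\})\ll J(L+O(1))$. By parts (b) and (c), every cube meeting $\cC+z_0$ satisfies $\cN(Q)\gg e^{k(z)}$. Hence $\cN(\{h\leq L\})\gg J(L-O(1))$. The theorem follows from \eqref{eq:sandwich}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Here $a=1$ and $b=\rho+j_c$. We first show that for every fixed $A$, the cubes that meet
\[
\{h\leq L,\quad t_\xi\geq0\text{ for all }\xi,\quad -C_1\leq\min_i\ell_i\leq A\}
\]
satisfy $\sum e^{k(z)}=o(BL^{b-1})$. Fix the non-junior coordinates. In the remaining $b$ coordinates, the part of the slice $\{h=u\}$ covered by these cubes has volume $o(u^{b-1})$ as $u\to\infty$, since no $\ell_i$ vanishes identically in those coordinates. The same volume is $O((1+|u|)^{b-1})$ uniformly, since $h$ is proper on $\cC$. By \eqref{eq:adequate}, $e^{k-h}$ decays exponentially in the non-junior coordinates. The claim follows by dominated convergence.

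Apply Lemma \ref{lem:main}(c) and (d) to these cubes and part (b) to the others. Since $\epsilon$ is arbitrary, we obtain
\[
\cN(\{h\leq L\})=\cM(\cC\cap\{h\leq L\})+o(BL^{b-1}).
\]
Let $\sigma(u,t)$ be the $(\rho-1)$-dimensional volume of the polytope of $\beta\in\fa$ with $h(\beta,t)=u$ and all $\ell_i(\beta,t)\geq0$. By \eqref{eq:I} and \eqref{eq:adequate}, the main term is a positive constant times
\[
BL^{\rho-1}\int_0^Le^{-u}\sum_dw_\infty(d)\prod_\xi d_\xi^{-\age(\xi)-c(\xi)}\ \sigma\Big(1-\frac uL,\frac{t(d)}L\Big)\,du.
\]
On $[0,1]\times\RR_{\geq0}^{\Xi^*}$ the function $\sigma$ is bounded and has compact support. It is continuous at $(1,t)$ for almost every $t$ in the junior orthant, and it is positive near $(1,0)$. By Lemma \ref{lem:levels}(c) and dominated convergence, the integral is asymptotic to a positive constant times $L^{j_c}$.

Thus $\cN(\{h\leq L\})\sim C_\eta BL^{b-1}$ for some $C_\eta>0$. By \eqref{eq:sandwich}, the upper and lower limits of $N_{\det V,c}(B)/BL^{b-1}$ are finite and positive, and their ratio is at most $e^{2\eta}$. These limits do not depend on $\eta$, so they are equal.
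\end{proof}

\appendix
\section{A result about lattices}

\subsection{Nondivergence}
We use the following theorem of Dani \cite{dani} (see also \cite{DM}). A subspace of $\RR^n$ is \textit{rational} for a lattice if it is spanned by lattice vectors.

\begin{theorem}\label{thm:dani}
For every $n$ and every $\epsilon>0$ there is a compact set $\mathcal K$ of unimodular lattices in $\RR^n$ with the following property. Let $(u_\tau)$ be a unipotent one-parameter subgroup of $SL_n(\RR)$, and let $M$ be a unimodular lattice with no proper nonzero rational subspace stable under $(u_\tau)$. Then the set of $\tau\geq0$ with $u_\tau M\notin\mathcal K$ has upper density at most $\epsilon$.
\end{theorem}

\begin{lemma}\label{lem:round}
For every $\epsilon>0$ there is a constant $C(\epsilon)$ with the following property. Fix a level $d$ and a point $\beta\in\fa$. For all $g$ in the fiber of $G(F)\backslash G(\AA)$ over $\beta$, outside a set of measure at most $\epsilon$, each $M_i=M_i(g,d)$ has a $\ZZ$-basis of vectors of length at most $C(\epsilon)(\covol M_i)^{1/\operatorname{rank}M_i}$.
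\end{lemma}
\begin{proof}
We may treat one $i$ at a time. If $\dim V_i=1$, multiply a shortest vector by a $\ZZ$-basis of $\OO_F$. This shows that the successive minima of $M_i$ are comparable for every $g$, which gives the claim.

Suppose $\dim V_i>1$. The connected group $G_\infty=G^{\der}(F_\infty)$ acts on the fiber by right translation. It preserves the finite measure there, and $M_i(gu,d)=u^{-1}M_i(g,d)$ for $u\in G_\infty$. Choose a unipotent one-parameter subgroup $(u_\tau)$ of $G_\infty$ that projects nontrivially to every simple factor.

We claim that for almost every $g$, the lattice $M_i(g,d)$ has no proper nonzero rational subspace stable under $(u_\tau)$. The rational subspaces have the form $g_\infty^{-1}(W\otimes_\QQ\RR)$, where $W$ is one of the countably many $\QQ$-subspaces of $V_i(F)$. For fixed $W$, stability is a real analytic condition on $g_\infty$. If it holds on a set of positive measure, then it holds on a connected component of $G(F_\infty)$. The corresponding conjugates of $(u_\tau)$ generate $G_\infty$, so $W$ is stable under the $F$-vector space $\operatorname{Lie}G^{\der}$. This space generates the ring $\End_F(V_i)$, because $V_i$ is absolutely irreducible and nontrivial for $G^{\der}$. Hence $W$ is $0$ or $V_i(F)$, which proves the claim.

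Rescale the lattices to covolume $1$. By Theorem \ref{thm:dani}, almost every trajectory spends at most an $\epsilon$ proportion of its time outside $\mathcal K$. By invariance of the measure and Fatou's lemma, the proportion of $g$ with $M_i(g,d)\notin\mathcal K$ is at most $\epsilon$. The lattices in $\mathcal K$ have bases of bounded length. Neither $\mathcal K$ nor the volume of the fiber depends on $d$ or $\beta$, so the lemma follows after rescaling $\epsilon$.
\end{proof}

\end{document}
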